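\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Trace Reconstruction from Synchronisation Channels\\ in Time $\exp(\log^{2+o(1)} n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
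\maketitle

\begin{abstract}
The {\em trace reconstruction problem} asks us to recover an unknown string of $n$ bits from independent noisy copies of it.
For arbitrary compositions of insertion, deletion and bit-flip channels, Rubinstein solved it with time and sample complexity $\exp(\wt O(n^{1/5}))$.
For the deletion channel alone, Burudgunte, Valiant and Wang recently proved a quasipolynomial sample bound.
The best known bound for that channel, due to OpenAI, is $\exp(O(\log^3 n\,(\log\log n)^6))$.

We give an algorithm with time and sample complexity $\exp(\log^{2+o(1)} n)$.
It applies to every composition of insertion, deletion and bit-flip channels, and to a much larger class of memoryless channels.
The bound is new even for the sample complexity of the deletion channel.

The algorithm estimates coarse statistics of the string by running a linear automaton on each trace.
It then refines them through about $\log_2\log n$ scales, using frequency marching and linear programming.
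Each scale divides the number of correct digits by a factor arbitrarily close to $4$.
\end{abstract}

\section{Introduction}

\subsection{The Trace Reconstruction Problem}

A string $x \in \{\pm1\}^n$ is sent many times through a noisy channel $\mcC$. We wish to recover it from the outputs, which are called {\em traces}.
The standard noise models are the following.
The {\em deletion channel} removes each bit with probability $\delta<1$.
The {\em insertion channel} places $j$ uniformly random bits before each bit with probability $(1-\eta)\eta^j$, where $\eta<1$.
The {\em symmetry channel} flips each bit with probability $\sigma<1/2$.
We study the worst-case problem, in which the algorithm must succeed on every $x$.

The problem goes back to Batu et al.~\cite{BKKM}.
For the deletion channel, Holenstein et al.~\cite{HMPW} showed that $\exp(\wt O(n^{1/2}))$ traces suffice.
De et al.~\cite{DOS} and Nazarov and Peres~\cite{NP} lowered this to $\exp(O(n^{1/3}))$, and Chase~\cite{Chase} lowered it to $\exp(\wt O(n^{1/5}))$.
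Cheraghchi et al.~\cite{CDRV} carried the $\exp(O(n^{1/3}))$ bound over to a broad family of synchronisation channels.
Rubinstein~\cite{Rub} used the quasi-probability method to reach Chase's bound, in both time and samples, for every composition of the three channels above.

In 2026, Burudgunte, Valiant and Wang~\cite{BVW} proved that $\exp(\log^{O(1)} n)$ traces suffice for the deletion channel.
Two preprints of OpenAI then obtained the bound $\exp(O(\log^3 n\,(\log\log n)^6))$, for the number of traces~\cite{OAIa} and for the running time~\cite{OAIb}.
A third~\cite{OAIc} showed that $n^{\Omega(\log\log n)}$ traces are necessary.
All four papers concern deletions only. To our knowledge, the bound of~\cite{Rub} has remained the best one for composite channels.

We improve the upper bound in both settings.

\begin{theorem}[Main Result]\label{thm:main}
Let $\mcC=\mcC_1\circ\cdots\circ\mcC_L$ be a composition of insertion, deletion and symmetry channels, and let $\alpha>0$.
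There is an algorithm with time and sample complexity $\exp(O(\log^{2+\alpha} n))$ that, for all large $n$, recovers every $x\in\{\pm1\}^n$ from its traces with probability at least $1-1/n$.
\end{theorem}

\begin{remark}
The channel is fixed and known, and implied constants may depend on it and on $\alpha$. Logarithms are natural unless a base is shown.
\end{remark}

\paragraph{General Memoryless Channels}
Our proof uses very little about the noise.

\begin{definition}[Regular Channel]
A {\em memoryless channel} replaces each input bit $b$, independently, by a random word $Z_b$.
Let $M_{b,b'}$ be the expected number of occurrences of $b'$ in $Z_b$. The channel is {\em regular} if
\begin{itemize}[nosep]
\item $\E\, t^{|Z_b|}<\infty$ for some $t>1$ and both values of $b$, and
\item the $2\times2$ matrix $M$ is invertible, and its two rows have the same sum $\ell$.
\end{itemize}
\end{definition}

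For running times, we assume that the law of $Z_b$ can be computed to within $\xi$ in total variation in time $\poly(1/\xi)$.
For the compositions in Theorem~\ref{thm:main}, this is done by enumerating intermediate words of length $O(\log(1/\xi))$.

\begin{theorem}[Reconstruction from Regular Channels]\label{thm:regular}
The conclusion of Theorem~\ref{thm:main} holds for every regular channel.
\end{theorem}

The deletion, insertion and symmetry channels are regular. Their matrices have equal row sums, and their eigenvalues on $(1,-1)$ are $1-\delta$, $1$ and $1-2\sigma$.
Composition multiplies the matrices and preserves exponential tails, so Theorem~\ref{thm:regular} implies Theorem~\ref{thm:main}.
It also covers, for example, geometric or Poisson repetitions, biased insertions and asymmetric flips.

\subsection{Multiscale Reconstruction and Frequency Marching}

This subsection is an informal overview.
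Over a distance $W$, the channel moves positions by about $\sqrt W$.
Traces therefore reveal only the low frequencies of a sequence $f$ derived from $x$.
However, a product $\wh f(\theta_1)\cdots\wh f(\theta_m)$ of local Fourier coefficients varies slowly along the string when $\theta_1+\dots+\theta_m\approx0$, even if the individual frequencies are much larger.
If we can recover $f$ from such {\em balanced products}, we can pass from resolution $W$ to resolution about $\sqrt W$.
After about $\log_2\log n$ such steps we can read a single bit.

Suppose that the balanced products are known to within $e^{-E}$, and that the average of $-\log|\wh f(\theta)|$ is $\mu$.

\paragraph{Example 1: A Large Spectrum}
By averaging, for each small $\psi$ there is a pair $\Pi(\psi)=\wh f(\theta+\psi)\overline{\wh f(\theta)}$ of size at least $e^{-2\mu}$.
Both $\Pi(0)$ and $\Pi(\psi)\overline{\Pi(\psi')}$, for $\psi'\approx\psi$, are balanced.
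Repeated division therefore gives every $\Pi(\psi)$, and then $\wh f(\psi)$, with relative error about $e^{4\mu-E}$.
This is a form of {\em frequency marching} (see~\cite{BBMZS}). It is useful when $\mu<E/4$.

\paragraph{Example 2: A Small Spectrum}
If $\mu\ge E/4$, then $0$ is already a good estimate of $\wh f$, on logarithmic average.
We know $f$ up to the first unknown bit, so its unknown part is supported on a half-line.
Jensen's inequality then determines the beginning of this part to within $e^{-\mu}$.

\medskip
In both cases we keep about a quarter of our digits. The total loss is $4^{\log_2\log n}=\log^2 n$.

\paragraph{Relation to Earlier Work}
The induction on scales around the first unknown bit, the use of Fourier products and the use of Jensen's inequality are due to~\cite{BVW}.
Chains of frequency pairs and products of four factors appear in~\cite{OAIa,OAIb}.
The paper~\cite{OAIa} also tracks magnitudes and relative errors separately, and~\cite{OAIb} uses analytic continuation in one parameter to pass from the input to the traces.
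We use all of these ideas, as well as signed Monte Carlo sampling as in~\cite{Rub} and bit-by-bit linear programming as in~\cite{HMPW}.

Three separate costs in~\cite{OAIa,OAIb} are of order $\log^3 n$, and we lower each of them.
\begin{enumerate}
\item {\em Accuracy.} Those papers lose a factor of about $8$ per scale. The averaging in Example 1 is lossless only when $\psi$ is much smaller than the width of the averaging measure. We take the pairs from a much wider measure than the one used in Jensen's inequality, and choose the two widths by the pigeonhole principle. This gives a factor close to $4$.
\item {\em The finest scales.} The statistics in~\cite{OAIa} combine about $\log^2n$ blocks of about $\log n$ bits each. We start from single bits, and for a constant number of steps we enlarge the scale only by a factor of $\log^\eps n$. The resulting overhead is $\log^{O(\eps)} n$.
\item {\em Decoding.} The decoder of~\cite{OAIb} uses moment matrices of degree about $\log^2 n$ in $n$ variables. We compute the statistics of each scale directly from those of the next coarser one.
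\end{enumerate}
Finally, we handle general channels by inverting their action on matrices.

\subsection{Organization of the Paper}
Section~\ref{sec:signals} defines the statistics, states the three lemmas we need and presents the algorithm.
Section~\ref{sec:marching} proves the two lemmas that move between scales.
Section~\ref{sec:channels} shows how to estimate the coarsest statistics from traces.
Section~\ref{sec:algorithm} completes the proof of Theorem~\ref{thm:regular}.

\section{Trace Reconstruction and Multiscale Signals}\label{sec:signals}

We recover the bits from left to right.
Extend $x$ by zeros on the left and by ones on the right, and number the positions so that the first unknown bit is $x_0$.
Let $x^*$ be the known string that agrees with $x$ at negative positions and equals $1$ elsewhere.

A {\em signal} is a rule that assigns to a string a sequence $f:\Z\to\C$, with $|f|\le1$, such that $f(t)$ depends only on the bits at positions up to $t$.
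We write $f$ for its value on $x$ and $f^*$ for its value on $x^*$.
The difference $h_f=f-f^*$ vanishes for $t<0$, and we set
\[
H_f(s)=\sum_{t\ge0}h_f(t)e^{-st}\qquad(\operatorname{Re}s>0).
\]

\subsection{Parameters and Windows}

Fix $0<\eps<1/100$. Implied constants may depend on $\eps$, and $n$ is large in terms of $\eps$ and the channel. Put
\[
K=3000/\eps,\qquad Q=(K+1/\eps)/\eps,\qquad r=\lceil1/\eps\rceil,\qquad R=\log^\eps n.
\]
The scale of level $j$ is given by
\[
\lambda_0=2,\qquad \lambda_{j+1}=\min\{\lambda_j/R,\ \lambda_j^2\log^5n\},
\]
and $J$ is the first index with $\lambda_J\le1/n$.
Each level has two accuracy parameters, a frequency bound and a damping:
\[
B_j=R(4+50\eps)^j,\quad E_j=(4+10\eps)B_j,\quad \Theta_j=Q^{r+1}\lambda_j,\quad \rho_j=\min\{\Theta_j/200,\ \lambda_j^2\log^5n\}.
\]
It also has a set of {\em rates} and a set of {\em window lengths}:
\[
\Lambda_j=\{Q^k\lambda_j:0\le k\le r\},\qquad \mcW_j=\{\lfloor\eps E_j/\lambda\rfloor:\lambda\in\Lambda_{j+1}\}.
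\]

\begin{claim}\label{clm:params}
We have $J\le\log_2\log n+O(1)$ and $\lambda_J\ge n^{-2}$. Uniformly in $j<J$ and $W\in\mcW_j$:
\begin{enumerate}[label=(\alph*),nosep]
\item $W$ and $1/\lambda_{j+1}$ are at most $e^{o(B_j)}$;
\item every rate in $\Lambda_{j+1}$ is $o(1)$, and $\lambda_jW=\Omega(RB_j)$;
\item $\rho_j\ge\lambda_{j+1}$ and $\rho_jW=O(RB_j)$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $\lambda_j\le2R^{-j}$, after $O(1)$ steps we have $\lambda_j\log^5n\le1/e$.
Each step replaces this quantity by at most its square, which bounds $J$.
The inequality $\lambda_{j+1}\ge\min\{\lambda_j/R,\lambda_j^2\}$ gives $\lambda_J\ge n^{-2}$.
By induction it also gives $\lambda_j\ge R^{-2^j}$, and (a) follows.
Part (b) follows from $\lambda_{j+1}\le\lambda_j/R$ and $W=\Theta(B_j/\lambda_{j+1})$.
Comparing the two minima gives $\lambda_{j+1}\le\rho_j=O(R\lambda_{j+1})$, which proves (c).
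\end{proof}

Fix $j<J$ and $W\in\mcW_j$. Let $u_a$ be the uniform distribution on $\{0,\dots,a-1\}$, and put
\[
D=\lceil3E_j\rceil,\qquad a=\lfloor W/(4D)\rfloor,\qquad a'=\lceil9/\Theta_j\rceil,\qquad D'=\lfloor W/(4a')\rfloor.
\]
Our {\em window} is the convolution $\phi=\frac12\,u_{W+1}*u_a^{*D}*u_{a'}^{*D'}$.
To estimate it from traces, we replace it by a mixture of damped exponentials of low frequency.
With $\Phi(\omega)=\sum_v\phi(v)e^{(\rho_j-\ii\omega)v}$, define the real sequence
\begin{equation}\label{eq:kappa}
\kappa(v)=\frac1{2\pi}\int_{|\omega|\le\min\{\pi,\Theta_j\}}\Phi(\omega)\,e^{(-\rho_j+\ii\omega)v}\,d\omega\qquad(v\ge0).
\end{equation}
We write $\nabla f(t)=f(t)-f(t-1)$.

\begin{claim}\label{clm:window}
The window $\phi$ is nonnegative and supported on $[0,3W/2]$. It attains its maximum $1/(2W+2)$ at every integer in $[W/2,W]$. Moreover,
\[
\|\nabla^k\phi\|_1\le(16D/W)^k\quad(0\le k\le D),\qquad |\Phi|\le e^{2\rho_jW},\qquad\|\kappa-\phi\|_1\le e^{-5E_j}.
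\]
\end{claim}

\begin{proof}
The distribution $u_a^{*D}*u_{a'}^{*D'}$ is supported on $[0,W/2]$. This gives the first assertions and the bound on $\Phi$.
Claim~\ref{clm:params}(b) gives $W/D\to\infty$, so $\|\nabla u_a\|_1=2/a\le16D/W$. Applying each difference to a separate copy of $u_a$ bounds $\nabla^k\phi$.

Write $\rho=\rho_j$ and $\Theta=\Theta_j$. If $\Theta\ge\pi$, then $\kappa=\phi$ by Fourier inversion.
Otherwise, for $\Theta\le|\omega|\le\pi$, each copy of $u_{a'}$ contributes to $\Phi(\omega)$ a factor of modulus
\[
\frac{|e^{(\rho-\ii\omega)a'}-1|}{a'\,|e^{\rho-\ii\omega}-1|}\le\frac{\pi e^{\rho a'}}{a'|\omega|}\le e^{\rho a'-1}.
\]
Since $a'\le13/\Theta$ and $\rho\le\Theta/200$, we get $|\Phi(\omega)|\le e^{3\rho W/2-D'}\le e^{1-\Theta W/100}$ at these frequencies.
Hence $\|\kappa-\phi\|_1\le e^{1-\Theta W/100}/(1-e^{-\rho})$, which is at most $e^{-5E_j}$ by Claim~\ref{clm:params}.
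\end{proof}

\subsection{The Signals and the Algorithm}

\begin{definition}[Signals of Level $j$]
The family $\mcF_0$ contains only the signal $t\mapsto x_t$. The family $\mcF_{j+1}$ consists of all signals
\begin{equation}\label{eq:signal}
F(t)=\prod_{l=1}^m\ \sum_{v\ge0}\kappa(v)\,e^{\ii\theta_lv}f_l(t-v),
\end{equation}
where $1\le m\le4$, $f_l\in\mcF_j$, the sequence $\kappa$ belongs to some $W\in\mcW_j$, and
\[
\theta_l\in e^{-2E_j}\Z,\qquad|\theta_l|\le\Theta_j,\qquad|\theta_1+\dots+\theta_m|\le2/W.
\]
\end{definition}

These are signals because $\|\kappa\|_1\le1$. Each family is closed under complex conjugation.
We have $\log|\mcF_{j+1}|\le4\log|\mcF_j|+O(B_j)$, and $B_j$ grows geometrically with ratio above $4$. Therefore $|\mcF_j|=e^{O(B_j)}$.

The algorithm alternates between two kinds of data.

\begin{definition}[Products and Transforms]
For $W\in\mcW_j$, the {\em $W$-products of level $j$} are estimates of $F(W)$, to within $\frac12e^{-E_j}$, for all $F\in\mcF_{j+1}$ with window length $W$.

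For $\lambda\in\Lambda_j$, the {\em $\lambda$-transforms of level $j$} are estimates of $H_f(\lambda+\ii\omega)$, to within $e^{-(1-6\eps)B_j}$, for all $f\in\mcF_j$ and $|\omega|\le K\lambda$.
\end{definition}

\begin{lemma}[Estimation]\label{lem:estimate}
Let $W=\lfloor\eps E_{J-1}/\lambda_J\rfloor$. For a regular channel, the $W$-products of level $J-1$ can be computed with failure probability at most $n^{-2}$, using $\poly(n)\,e^{O(RB_J)}$ time and traces.
\end{lemma}

\begin{lemma}[Frequency Marching]\label{lem:march}
Given the $W$-products of level $j$ for any one $W\in\mcW_j$, we can find some $\lambda\in\Lambda_j$ and the $\lambda$-transforms of level $j$, in time $\poly(n)\,e^{O(B_j)}$.
\end{lemma}

\begin{lemma}[Inversion]\label{lem:invert}
Given the $\lambda$-transforms of level $j+1$, we can compute the $W$-products of level $j$ for $W=\lfloor\eps E_j/\lambda\rfloor$, in time $\poly(n)\,e^{O(B_j)}$.
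\end{lemma}

\begin{algorithm}[!ht]
\caption{Recovering the Next Bit}\label{alg:bit}
\KwIn{Traces of $x$, and the bits $x_t$ for $t<0$}
\KwOut{The bit $x_0$}
Estimate the products of level $J-1$ from the traces (Lemma~\ref{lem:estimate})\;
\For{$j\gets J-1$ \textup{down to} $0$}{
Compute $\lambda\in\Lambda_j$ and the $\lambda$-transforms of level $j$ (Lemma~\ref{lem:march})\;
\lIf{$j>0$}{compute the products of level $j-1$ (Lemma~\ref{lem:invert})}
}
\Return $1$ if the estimate of $H_x(\lambda)$ has real part above $-1$, and $-1$ otherwise\;
\end{algorithm}

\begin{remark}
The reference signals $f^*$ are computed by direct convolution.
At level $j$, integrals and minima over a frequency are computed on nets, and arithmetic is rounded, to precision $e^{-CB_j}$ for a large constant $C$.
The functions involved are explicit step functions or have Lipschitz constant $e^{O(B_j)}$, and our estimates have room for these errors. We do not display them.
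\end{remark}

\section{The Frequency Marching Method}\label{sec:marching}

In this section we fix $j$ and write $B,E,\Theta$ for $B_j,E_j,\Theta_j$.

\subsection{From Products to Transforms}

For $s=\lambda+\ii\omega$ with $\lambda>0$, let $P_s$ be the probability measure on $\R$ with density
\[
\frac{\lambda}{\pi(\lambda^2+(\theta-\omega)^2)}.
\]
We need three facts about it.
It gives mass at most $\eps$ to the set $|\theta-\omega|>\lambda/\eps$.
The logarithm of its density is $(1/\lambda)$-Lipschitz.
Finally, every finite sum $G(s)=\sum_{t\ge0}c_te^{-st}$ is bounded and analytic in the right half-plane, and so satisfies Jensen's inequality (see~\cite{Garnett}):
\begin{equation}\label{eq:jensen}
\log|G(s)|\le\int\log|G(\ii\theta)|\,dP_s(\theta).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:march}]
Put $w(t)=\phi(W-t)$, and define the local Fourier transform
\[
\wh f(\theta)=\sum_tw(t)f(t)e^{-\ii\theta t}.
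\]
For $f\in\mcF_j$, it is bounded by $1$ and is $W$-Lipschitz. Its complex conjugate is the transform of $\bar f$ at $-\theta$.
By Claim~\ref{clm:window}, the signal~\eqref{eq:signal} satisfies
\[
\Big|F(W)-e^{\ii W(\theta_1+\dots+\theta_m)}\prod_l\wh{f_l}(\theta_l)\Big|\le4e^{-5E}.
\]
Call $\prod_{l\le m}\wh{f_l}(\theta_l)$ {\em balanced} if $m\le4$, $f_l\in\mcF_j$, $|\theta_l|\le\Theta$ and $|\sum_l\theta_l|\le1/W$.
By rounding each frequency towards zero to the grid $e^{-2E}\Z$, we know every balanced product to within $e^{-E}$.

\paragraph{Measuring the Spectrum}
The product $|\wh f(\theta)|^2$ is balanced.
Clip the real part of its estimate to $[e^{-4B},1]$, and write the result as $e^{-2m_f(\theta)}$.
For $|\theta|>\Theta$, set $m_f(\theta)=2B$.
Then $m_f:\R\to[0,2B]$ is a known step function. Since $e^{-E}\le\frac12e^{-4B}$,
\begin{equation}\label{eq:mag}
|\wh f(\theta)|\le2e^{-m_f(\theta)}\ \text{ if }|\theta|\le\Theta,\qquad
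|\wh f(\theta)|\ge\tfrac12e^{-m_f(\theta)}\ \text{ if }m_f(\theta)<2B.
\end{equation}

For $0\le k\le r$, let $S_k$ be the segment $\{Q^k\lambda_j(1+\ii v):|v|\le K\}$, and put
\[
\mu_k=\min\Big\{B,\ \min_{f\in\mcF_j,\ s\in S_k}\int m_f\,dP_s\Big\}.
\]
These numbers lie in $[0,B]$, and $r\eps\ge1$. Hence there is some $k<r$ with
\[
\mu_{k+1}\le\mu_k+\eps B.
\]
Fix such a $k$, and set $\lambda=Q^k\lambda_j$, $\mu=\mu_k$ and $I=[-\eps Q\lambda,\eps Q\lambda]\subseteq[-\Theta,\Theta]$.
Since $\eps Q=K+1/\eps$, we have $P_s(\R\setminus I)\le\eps$ for all $s\in S_k$.

Our next goal is to find, for each $f\in\mcF_j$, an estimate $\wt f:I\to\C$ and a function $e_f:\R\to[0,2B]$ such that
\begin{equation}\label{eq:goal}
|\wt f-\wh f|\le3e^{-e_f}\ \text{ on }I,\qquad\int e_f\,dP_s\ge(1-2\eps)B\ \text{ for all }s\in S_k.
\end{equation}
If $\mu\ge(1-2\eps)B$, then $\wt f=0$ and $e_f=m_f$ satisfy~\eqref{eq:goal}.

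\paragraph{Marching}
Suppose instead that $\mu<(1-2\eps)B$.
Then $\mu_{k+1}<(1-\eps)B$, so $\mu_{k+1}=\int m_g\,dP_{s'}$ for some $g\in\mcF_j$ and $s'\in S_{k+1}$.
Every $\psi\in I$ has $|\psi|\le\eps\operatorname{Re}s'$.
Translation by $\psi$ therefore changes the density of $P_{s'}$ by a factor of at most $e^\eps\le1+2\eps$, and
\[
\int\big(m_g(\theta)+m_g(\theta+\psi)\big)\,dP_{s'}(\theta)\le\nu,\qquad\text{where }\nu=(2+2\eps)\mu_{k+1}.
\]
Note that $\nu<2B$ and $\nu\le2\mu+4\eps B$.
Choose $\theta_\psi$ at which the integrand is at most $\nu$.
Both of its terms are then below $2B$, so both frequencies lie in $[-\Theta,\Theta]$. By~\eqref{eq:mag},
\[
\Pi(\psi):=\wh g(\theta_\psi+\psi)\,\overline{\wh g(\theta_\psi)}\qquad\text{satisfies}\qquad|\Pi(\psi)|\ge\tfrac14e^{-\nu}.
\]

The product $\Pi(0)$ is balanced, and so is $\Pi(\psi)\overline{\Pi(\psi')}$ whenever $|\psi-\psi'|\le1/W$.
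We know each of them with relative error at most
\[
16e^{2\nu-E}\le16e^{-4(B-\mu)-2\eps B}.
\]
Walk from $0$ to $\psi$ in steps of length at most $1/W$, dividing at each step by the previous estimate.
There are at most $\Theta W+1=e^{o(B)}$ steps, and each adds its relative error.
We thus obtain $\Pi(\psi)$ with relative error at most $e^{-4(B-\mu)-\eps B}$.

The product $\wh f(\psi)\overline{\Pi(\psi)}$ is also balanced. One more division gives $\wh f(\psi)$ with error at most
\[
e^{-4(B-\mu)}|\wh f(\psi)|+8e^{\nu-E}.
\]
We do this at the grid points of $I$, and extend the result $\wt f$ to $I$ by rounding.
Put $u=2(B-\mu)\in(0,2B]$ and $e_f=\min\{m_f+u,\,2B\}$.
By~\eqref{eq:mag}, the error on $I$ is at most $2e^{-m_f-u}+e^{-2B}\le3e^{-e_f}$.
The function $m\mapsto\min\{m+u,2B\}$ is concave on $[0,2B]$, so $e_f\ge u+(1-\frac u{2B})m_f$. For $s\in S_k$, this gives
\[
\int e_f\,dP_s\ge u+\Big(1-\frac u{2B}\Big)\mu=\mu+u\Big(1-\frac\mu{2B}\Big)\ge\mu+\frac u2=B.
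\]
This proves~\eqref{eq:goal} in the second case.

\paragraph{Using the Known Prefix}
Fix $f$. We have $\wh f(\theta)=\wh{f^*}(\theta)+\sum_{t=0}^Ww(t)h_f(t)e^{-\ii\theta t}$, and the first term is known.
By linear programming, find $\wt h:\{0,\dots,W\}\to\C$, with real and imaginary parts in $[-2,2]$, such that the real and imaginary parts of
\[
\wh{f^*}(\theta)+\sum_{t=0}^Ww(t)\wt h(t)e^{-\ii\theta t}-\wt f(\theta)
\]
have absolute value at most $4e^{-e_f(\theta)}$ at every grid point $\theta\in I$.
This program has size $e^{O(B)}$, and $h_f$ is a solution by~\eqref{eq:goal}.

Let $G(s)=\sum_{t=0}^Ww(t)(\wt h(t)-h_f(t))e^{-st}$.
Then $|G(\ii\theta)|\le10e^{-e_f(\theta)}$ on $I$, and $|G(\ii\theta)|\le10$ everywhere.
For $s\in S_k$, inequalities~\eqref{eq:jensen} and~\eqref{eq:goal} give
\[
\log|G(s)|\le\log10-\int_Ie_f\,dP_s\le\log10-(1-4\eps)B.
\]
We output $(2W+2)\sum_{t=0}^Ww(t)\wt h(t)e^{-st}$ as the estimate of $H_f(s)$.
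The weight $(2W+2)w(t)$ equals $1$ for $0\le t\le W/2$, and lies in $[0,1]$ elsewhere. So the error is at most
\[
(2W+2)|G(s)|+2\sum_{t>W/2}e^{-\lambda t}\le e^{-(1-6\eps)B},
\]
by Claim~\ref{clm:params}(a) and (b).
\end{proof}

\subsection{From Transforms to Products}

A balanced product varies slowly, so its low frequencies determine its values.

\begin{proof}[Proof of Lemma~\ref{lem:invert}]
Let $F\in\mcF_{j+1}$ have window length $W=\lfloor\eps E/\lambda\rfloor$, so that $\eps E/2\le\lambda W\le\eps E$.
Let $F^\circ$ be the signal obtained from~\eqref{eq:signal} by replacing $\kappa$ with $\phi$.
On every string, $|F-F^\circ|\le4e^{-5E}$, and
\[
F^\circ(t)=e^{\ii(\theta_1+\dots+\theta_m)t}\prod_l(\phi*g_l)(t),\qquad\text{where }g_l(t)=f_l(t)e^{-\ii\theta_lt}.
\]
The Leibniz rule for $\nabla$ and Claim~\ref{clm:window} give
\[
\|\nabla^DF^\circ\|_\infty\le(2/W+4\cdot16D/W)^D\le(66D/W)^D.
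\]

Let $s=\lambda+\ii\omega$ with $K\lambda\le|\omega|\le\pi$. Since $\lambda=o(1)$, we have $|1-e^{-s}|\ge K\lambda/2$.
The transform of $\nabla^Dh_{F^\circ}$ is $(1-e^{-s})^DH_{F^\circ}(s)$. Using $D\le4E$ and $K=3000/\eps$, we get
\[
|H_{F^\circ}(s)|\le\frac2{1-e^{-\lambda}}\Big(\frac{132D}{K\lambda W}\Big)^D\le\frac{2e^{-D}}{1-e^{-\lambda}}.
\]
Hence $|H_F(s)|\le e^{-2E}$ at these frequencies. Now use the inversion formula
\[
F(W)=F^*(W)+\frac1{2\pi}\int_{-\pi}^\pi H_F(\lambda+\ii\omega)\,e^{(\lambda+\ii\omega)W}\,d\omega.
\]
We substitute the given estimates for $|\omega|\le K\lambda$, and $0$ for the remaining frequencies.
For $\eps<1/100$ we have $(1-6\eps)B_{j+1}\ge(1+2\eps)E$.
The error is therefore at most $e^{\lambda W-(1+2\eps)E}\le\frac12e^{-E}$.
\end{proof}

\section{Inverting Synchronisation Channels}\label{sec:channels}

We now prove Lemma~\ref{lem:estimate}.
We first show that the output of a suitable linear automaton on $x$ can be estimated from traces.
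We then write our signals as mixtures of such automata.

For a matrix, $\|\cdot\|$ denotes the largest $\ell_1$ norm of a row.
Given matrices $U_+,U_-$ and a word $y=y_1\cdots y_m$, write $U_y=U_{y_m}\cdots U_{y_1}$.

\begin{definition}[Admissible Automaton]
An {\em automaton} with $S$ states consists of matrices $U_\pm\in\C^{S\times S}$, a start vector $\mathbf v$ with $\|\mathbf v\|_\infty\le1$, and an output coordinate.
Its output on a word $y$ is that coordinate of $U_y\mathbf v$.
It is {\em $(\gamma,\gamma')$-admissible} if $U_b=\operatorname{diag}(z_1,\dots,z_S)+V_b$, where for every $i$:
\begin{itemize}[nosep]
\item $v_i:=\max_b\|\row_i(V_b)\|_1\le\gamma(1-|z_i|)$, and
\item $z_i$ is either {\em slow}, meaning $|1-z_i|^2\le\gamma(1-|z_i|)$, or {\em fast}, meaning $|z_i|\le1-\gamma'$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:automaton}
For every regular channel there is $\gamma\in(0,1/2)$ such that the following holds for each fixed $\gamma'\in(0,1)$.
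Given a $(\gamma,\gamma')$-admissible automaton and $\xi\in(0,1/2)$, there is a randomised function of one trace of a word $y$ that is bounded by $\xi^{-O(1)}$, and whose expectation is within $\xi$ of the output on $y$.
It can be evaluated in time polynomial in $S$, $1/\xi$ and the lengths of $y$ and its trace.
\end{lemma}

\subsection{Automata Close to the Identity}

Suppose we run matrices $T_\pm$ on a trace of $y$. By independence, the expected product is $U_y$, where $U_b=\E\,T_{Z_b}$.
We would like to solve this equation for $T_\pm$ while keeping their norms at most $1$.

\begin{claim}\label{clm:slow}
For every regular channel there is $c\in(0,1)$ with the following property.
Suppose that $U_b=\operatorname{diag}(z_i)+V_b$, and that for all $i$,
\begin{equation}\label{eq:slow}
v_i+|1-z_i|^2\le c\,(1-|z_i|).
\end{equation}
Then there are matrices $T_\pm$ with $\|T_b\|\le1$ and $\E\,T_{Z_b}=U_b$.
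\end{claim}

\begin{proof}
In this proof, implied constants depend only on the channel.
Put $Y_b=U_b-I$, so that $\|Y_b\|\le2\sqrt c$. We look for $T_b=I+X_b$.
Expand each product, and group its terms by their two leftmost $X$ factors. This gives
\[
\E\,T_{Z_b}=I+\sum_{b'}M_{b,b'}X_{b'}+N_b(X),\qquad N_b(X)=\sum_{b',b''}X_{b'}X_{b''}\,G_{b,b',b''}(X).
\]
Write $\|X\|=\max_b\|X_b\|$. The matrices $G$ have norm at most $\E\,|Z_b|^2(1+\|X\|)^{|Z_b|}$.
By the exponential tails, this is $O(1)$ for small $X$. Likewise, $N$ has Lipschitz constant $O(\tau)$ on a ball of small radius $\tau$.
So for small $c$, the map $X\mapsto M^{-1}(Y-N(X))$ is a contraction of a ball of radius $O(\sqrt c)$.
Its fixed point $X$ satisfies $\E\,T_{Z_b}=U_b$.

It remains to bound the rows. Let $n_i=\max_b\|\row_i(N_b(X))\|_1$, and let $\mathbf e_i$ be the $i$th unit row vector.
The rows of $M^{-1}$ sum to $1/\ell$, so
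\begin{equation}\label{eq:row}
\row_i(X_b)=\frac{z_i-1}\ell\,\mathbf e_i+O(v_i+n_i),
\end{equation}
with the error measured in $\ell_1$.
Applying~\eqref{eq:row} to both factors of $X_{b'}X_{b''}$ gives
\[
n_i=O\big(|1-z_i|^2+\sqrt c\,(v_i+n_i)\big).
\]
For small $c$, it follows that $n_i=O(|1-z_i|^2+v_i)$.
Now use $|1+\zeta|\le1+\operatorname{Re}\zeta+|\zeta|^2/2$ and $\operatorname{Re}z_i\le|z_i|$ to obtain
\[
\|\row_i(T_b)\|_1\le1-\frac{1-|z_i|}\ell+O\big(v_i+|1-z_i|^2\big).
\]
By~\eqref{eq:slow}, this is at most $1$ when $c$ is small enough.
\end{proof}

\subsection{Slowing Down the Fast States}

\begin{proof}[Proof of Lemma~\ref{lem:automaton}]
Take $\gamma=c/4$.
For $s\in\C$, obtain $U_b(s)$ from $U_b$ by replacing each row that is not slow by the corresponding row of $I+s(U_b-I)$.
Let $p(s)$ be the output of this automaton on $y$. It is a polynomial in $s$, and we want $p(1)$.

\paragraph{Estimating $p$ on a Small Disc}
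Slow rows satisfy~\eqref{eq:slow}.
A modified row has diagonal term $z_i(s)=1-s(1-z_i)$, and its remaining part has norm at most $|s|v_i$.
At $s_0=\gamma\gamma'/4$, we have $1-|z_i(s_0)|\ge s_0(1-|z_i|)\ge s_0\gamma'$, and
\[
s_0v_i+|1-z_i(s_0)|^2\le s_0\gamma(1-|z_i|)+4s_0^2\le\tfrac c2\big(1-|z_i(s_0)|\big).
\]
So~\eqref{eq:slow} holds on a disc around $s_0$ whose radius depends only on $\gamma$ and $\gamma'$.
For $s$ in this disc, running the matrices of Claim~\ref{clm:slow} on a trace gives an unbiased estimate of $p(s)$ that is bounded by $1$.

\paragraph{Continuing to $s=1$}
Slow rows have norm at most $1$. A modified row has norm at most $|1-s|+|s|(1-\gamma'/2)$, which is below $1$ on $[s_0,1]$.
Hence $|p|\le1$ on a fixed complex neighbourhood of $[s_0,1]$.

Let $\chi(\zeta)=s_0-\beta\log(1-\beta'\zeta)$, where $\beta>0$ is a small constant and $\beta'\in(0,1)$ is chosen so that $\chi(1)=1+\beta$.
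The image of the closed unit disc lies within $O(\beta)$ of $[s_0,1]$, so the Taylor coefficients $c_m$ of $p\circ\chi$ are bounded by $1$.
We have $\chi(\zeta_1)=1$ for some constant $\zeta_1\in(0,1)$. For a suitable $m_0=O(\log(1/\xi))$,
\[
\Big|p(1)-\sum_{m<m_0}c_m\zeta_1^m\Big|\le\xi/2.
\]
Let $\zeta$ be uniform on a fixed circle around $0$ that $\chi$ maps into the small disc. Then $c_m=\E[p(\chi(\zeta))\zeta^{-m}]$.
Our estimator draws $\zeta$, estimates $p(\chi(\zeta))$ from the trace, and multiplies the result by $\sum_{m<m_0}(\zeta_1/\zeta)^m$.
It is bounded by $\xi^{-O(1)}$.

The matrices $T_\pm$ are found by the fixed point iteration in Claim~\ref{clm:slow}, which converges geometrically.
To reach precision $\xi'$, it suffices to use words $Z_b$ of length $O(\log(1/\xi'))$.
Since $\|T_b\|\le1$, rounding errors grow only linearly along the trace. This gives the running time.
\end{proof}

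\subsection{Signals as Mixtures of Automata}

For $|z|<1$, define the {\em filter}
\[
L_zf(t)=\gamma(1-|z|)\sum_{v\ge0}z^vf(t-v).
\]
A {\em monomial} is an expression built from copies of the signal $\gamma x$ by filters and pointwise products.

\begin{claim}\label{clm:monomial}
Consider a monomial with $k$ filters and $k'$ copies of $\gamma x$.
Its value at $t$ is the output, on the bits of the string up to position $t$, of an automaton with at most $2^{k+k'}$ states.
This automaton satisfies $v_i\le\gamma(1-|z_i|)$ for all $i$. Each $z_i$ is either zero or the product of the parameters of some subset of the filters.
\end{claim}

\begin{proof}
For $\gamma x$, take $U_b=\left(\begin{smallmatrix}1&0\\\gamma b&0\end{smallmatrix}\right)$, start at $(1,0)$, and output the second coordinate.

To apply $L_z$, add a new output state with initial value $0$.
Its row has diagonal entry $z$, and its remaining part is $\gamma(1-|z|)$ times the old output row. The old row has norm at most $1$.

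To multiply two monomials, take the tensor product of their automata.
Consider two rows whose diagonal terms have moduli $d_1$ and $d_2$. The remaining part of their tensor product has norm at most
\[
\gamma(1-d_1)d_2+\gamma d_1(1-d_2)+\gamma^2(1-d_1)(1-d_2)\le\gamma(1-d_1d_2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
We have $n\le W\le\poly(n)$, so position $W$ lies beyond the end of the input.
Appending a simulated trace of a block of ones turns a trace of $x$ into a trace of the extended string up to position $W$.

Fix $F\in\mcF_J$ and unfold its definition.
It contains at most $4^J$ copies of $x$, and at most $4^{J-j}$ convolutions that use a window of level $j$.
By~\eqref{eq:kappa}, each such convolution is an integral of filters $L_z$ with
\[
z=e^{-\rho_j+\ii\theta},\qquad|\theta|\le2\Theta_j.
\]
By Claims~\ref{clm:params} and~\ref{clm:window}, the density in this integral is at most $e^{O(RB_j)}$ in modulus.
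Draw the frequency in each integral independently and uniformly from its range.
Then $F(W)$ is the expectation of a random monomial times a known weight, whose modulus is at most
\begin{equation}\label{eq:overhead}
\gamma^{-4^J}\prod_{j<J}\exp\big(O(4^{J-j}RB_j)\big)=e^{O(RB_J)}.
\end{equation}

\paragraph{Admissibility}
Each monomial has at most $2\cdot4^J\le\log^3n$ filters.
By the definition of $\rho_j$, each filter satisfies either $|\theta|\le400\rho_j$ or $\theta^2\le\rho_j/\log^4n$.
Consider the product $z=e^{-\rho+\ii\theta}$ of the parameters of any subset of the filters.
Summing over the two kinds of filter, and applying Cauchy--Schwarz to the second kind, gives
\[
|\theta|\le400\rho+\sqrt{\rho/\log n},\qquad\text{and so}\qquad|1-z|^2\le2(401\rho)^2+2\rho/\log n.
\]
If $\rho\le10^{-7}\gamma$, the last expression is at most $\gamma\rho/2\le\gamma(1-|z|)$, so $z$ is slow.
Otherwise $z$ is fast, with the constant $\gamma'=1-\exp(-10^{-7}\gamma)$. Zero is also fast.
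By Claim~\ref{clm:monomial}, the monomial is therefore computed by a $(\gamma,\gamma')$-admissible automaton with $e^{O(B_J)}$ states.

\paragraph{Sampling Overhead}
Apply Lemma~\ref{lem:automaton} with $\xi=e^{-CRB_J}$ for a large constant $C$, and multiply by the weight.
By~\eqref{eq:overhead}, this gives an estimator of $F(W)$ with bias at most $\frac14e^{-E_{J-1}}$ and modulus at most $e^{O(RB_J)}$.
We average it over $e^{O(RB_J)}\log n$ independent traces.
Hoeffding's inequality and a union bound over $\mcF_J$ give the required accuracy, with failure probability at most $n^{-3}$.
By the exponential tails, all the traces have length $O(W)$ except with probability $e^{-\Omega(n)}$. We abort if a longer one occurs.
\end{proof}

\section{Efficient Trace Reconstruction Algorithm}\label{sec:algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Run Algorithm~\ref{alg:bit} once for each of the $n$ bits.
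With probability at least $1-1/n$, all the estimates from Lemma~\ref{lem:estimate} are accurate.
Assume that this happens, and that the bits before position $0$ are correct.
By Lemmas~\ref{lem:march} and~\ref{lem:invert}, the algorithm ends with a rate $\lambda\ge2$ and an estimate, to within $o(1)$, of
\[
H_x(\lambda)=\sum_{t\ge0}(x_t-1)e^{-\lambda t}.
\]
If $x_0=-1$, this sum is at most $-2$. If $x_0=1$, it is at least $-2/(e^2-1)>-1/2$.
So the output is $x_0$, and by induction the whole string is recovered.

The time and the number of traces are at most $\poly(n)\,e^{O(RB_J)}$. By Claim~\ref{clm:params},
\[
RB_J=R^2(4+50\eps)^J=O\big((\log n)^{2\eps+\log_2(4+50\eps)}\big)=O(\log^{2+21\eps}n).
\]
Choosing $\eps\le\alpha/21$ proves Theorem~\ref{thm:regular}, and with it Theorem~\ref{thm:main}.
\end{proof}

\section{Discussion}

For every fixed deletion probability in $(0,1)$, Theorem~\ref{thm:main} and the lower bound of~\cite{OAIc} place the logarithm of the sample complexity between $\Omega(\log n\log\log n)$ and $\log^{2+o(1)}n$.
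The upper bound now also holds for the running time, and for every regular channel.

The natural remaining question is whether $n^{O(\log\log n)}$ traces suffice. We have neither proved nor disproved this.
Our exponent $2$ equals $\log_2 4$: each level essentially squares the scale, and it multiplies both the degree of the signals and the required number of digits by about $4$.
To reach exponent $1$ in the same way, both factors would have to be close to $2$.
Products of two Fourier coefficients do not distinguish $f$ from $-f$, so such an argument would probably need more information about the signals than Lemma~\ref{lem:march} uses.

We have also not tracked the dependence on the channel.
The bounds of~\cite{OAIa,OAIb} are uniform in the deletion probability, and they become polynomial when it is at most $n^{-\Omega(1)}$. Our theorem does not replace them in those regimes.

\end{document}
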